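\documentclass[12pt,twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Torsion classes with large Galois image\\ for Bianchi groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

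Let $K\subset\C$ be an imaginary quadratic field, with ring of integers
$\cO$ and absolute Galois group $G_K$. For an open subgroup $U$ of
$\GL_2(\hat\cO)$, put
$$
Y_U\,=\,\GL_2(K)\backslash\bigl(\mathbb{H}^3\times\GL_2(\A_{K,f})\bigr)/U ,
$$
where $\mathbb{H}^3$ is hyperbolic space. Scholze \cite{Sc} has attached a
semisimple representation $\rho_\psi:G_K\to\GL_2(\Fb)$ to every system
$\psi$ of Hecke eigenvalues in the cohomology of $Y_U$ modulo $p$. Take as
coefficients the symmetric power $\Sym^k$ of the standard representation,
with $k>0$. In characteristic zero the cohomology is then entirely
Eisenstein, at every level (see \cite{Ha}). Thus, if $\rho_\psi$ is
irreducible, $\psi$ has no lift to characteristic zero in its own weight.
For $p$ no larger than about $k$, one can hope to obtain such $\psi$ from
cusp forms of other weights, because the coefficient modules break up
modulo $p$. For $p$ much larger than $k$, no construction is available.
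Torsion primes exceeding the weight are conspicuous in \c{S}eng\"un's
computations \cite{Se}, and the recent paper \cite{CD} studies the lifting
of torsion classes at higher level. However, as far as we know, it has
remained open whether there is a single level at which irreducible
$\rho_\psi$ occur with $p/k$ unbounded. The methods of analytic torsion
show that the torsion grows exponentially, both with the level (Bergeron
and Venkatesh \cite{BV}, for cocompact groups and strongly acyclic
coefficients) and with the weight (Marshall and M\"uller \cite{MM}, Pfaff
and Raimbault \cite{PR}). These theorems would be compatible with all of
the torsion being at small primes, or with all of it being Eisenstein.

\medskip

Our object is to prove that such irreducible representations exist, and
that they can even be taken to have large image. To describe the level, fix
a finite set $\Sigma$ of primes $v$ of $K$, lying above distinct rational
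primes $q_v$ which split in $K$. We assume that some member $\fq$ of
$\Sigma$ has $q_\fq\geq 11$, and put $N=\prod_{v\in\Sigma}q_v$. From now on,
\begin{equation}\label{level}
U=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\GL_2(\hat\cO)\ :\
a\equiv d\equiv 1,\ c\equiv 0 \bmod v\ \text{ for all } v\in\Sigma\right\}.
\end{equation}
The residues of $b$ and $c/q_v$ modulo $v$ define a homomorphism from $U$
onto $\Delta=\prod_{v\in\Sigma}(\Z/q_v\Z)^2$. We call a character $\chi$ of
$\Delta$ {\it generic} if it is non-trivial on each of these $2\,\#\Sigma$
cyclic factors. Let $F=K(\mu_N)$. If $\fp$ is a prime of $F$ above a prime
$p\nmid N$, reduction modulo $\fp$ makes $V_k=\chi\otimes\Sym^k(\Fb^{\,2})$
a representation of $U$, and so a local system on $Y_U$. By an {\it
eigensystem of weight $k$ modulo $p$} we mean a system of eigenvalues, of
the Hecke operators at the primes not dividing $pN\,\mathrm{disc}(K)$, which
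occurs in $H^1(Y_U,V_k)$ for some $\fp$ and some generic $\chi$.

\begin{thm}\label{t1}
Assume that $\Sigma$ contains a prime above $2$, and let $A\geq 1$. For all
even $k$ outside a set of density zero, there exist a prime $p>Ak$ and an
eigensystem $\psi$ of weight $k$ modulo $p$ such that $\rho_\psi(G_K)$
contains a conjugate of $\SL_2(\F_p)$.
\end{thm}

\noindent For example, one may take $K=\Q(\sqrt{-7})$ and $N=22$. We can
also give a lower bound for the number of primes which occur.

\begin{thm}\label{t2}
Under the same assumption, there exists $c>0$, depending only on $K$ and
$\Sigma$, with the following property. For all sufficiently large $x$,
there are at least
$$
c\,\frac{x\log\log x}{\log x}
$$
primes $p>c\,x\log\log x$ which admit an eigensystem $\psi$ modulo $p$, of
some even weight $k$ with $0<k\leq x$, such that $\rho_\psi(G_K)$ contains a
conjugate of $\SL_2(\F_p)$.
\end{thm}

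The assumption on $\Sigma$ forces $2$ to split in $K$. Without it, we prove
both theorems for every $K$, with the weaker conclusion that $\rho_\psi$ is
irreducible and is not of tetrahedral, octahedral or icosahedral type. We
should say that our primes exceed the weight only by a slowly growing
factor, although one expects much larger ones. We prove nothing about
torsion with trivial coefficients.

\medskip

The classes are found in \S2. We start from the formula of M\"uller
\cite{Mu} and Menal-Ferrer and Porti \cite{MP}, which expresses Reidemeister
torsion by values of Ruelle zeta functions at points where the Euler
product converges. It yields many multiplicative combinations of torsions
whose absolute values are very near to $1$, but different from $1$. There
are too many of these to be composed of small primes alone. Differences of
logarithms were used in a related way by Schinzel and Wirsing \cite{SW} for
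the prime factors of the partition function. In \S3, we show that the
generic character forces wild ramification on $\rho_\psi$, of a kind which
rules out all the small images. Generic characters are those of the simple
supercuspidal representations of Gross and Reeder \cite{GR}, and the device
of securing a large image by local conditions is familiar from Khare and
Wintenberger \cite{KW}. Local-global compatibility away from $p$ for torsion
classes is studied in \cite[\S3]{ACC}, where irreducibility is a hypothesis,
and much more generally by Hevesi \cite{He}. We need only a weak form of it,
which we derive directly from Scholze's construction.

\section{Ruelle zeta values and Reidemeister torsion}

Put $\Gamma=\GL_2(K)\cap U$. A root of unity of degree at most $4$ which is
congruent to $1$ modulo a prime above $q_\fq$ is equal to $1$. Hence
$\Gamma$ is a torsion-free subgroup of $\SL_2(\cO)$ whose cusp stabilizers
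are unipotent. For the same reason, all components of $Y_U$ are manifolds
with unipotent cusp stabilizers. The elementary matrices in $\Gamma$ show
that $\Gamma$ maps onto $\Delta$. Throughout this section, implied constants
depend only on $K$ and $\Sigma$.

We shall say that $(k,p)$ is a {\it torsion pair} if $p>k>0$, $p\nmid N$,
and $H^1(\Gamma,V_k)\neq 0$ for some $\fp$ and some generic $\chi$. As
$\Gamma\backslash\mathbb{H}^3$ is a component of $Y_U$, there is then an
eigensystem of weight $k$ modulo $p$.

\begin{thm}\label{pairs}
{\rm (i)} Let $A\geq 1$. For all even $k$ outside a set of density zero,
there is a torsion pair $(k,p)$ with $p>Ak$. {\rm (ii)} There exists $c>0$
such that, for all large $x$, at least $c\,x\log\log x/\log x$ primes
$p>c\,x\log\log x$ belong to a torsion pair $(k,p)$ with $k$ even and
$k\leq x$.
\end{thm}

We first dispose of the boundary. For $v$ in $\Sigma$, write $I_v$ for the
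factor of $U$ at $v$, and $\chi_v$ for the restriction of $\chi$ to $I_v$.

\begin{lem}\label{cusp}
Let $\chi$ be generic, let $v\in\Sigma$, and let $U'$ be an open subgroup of
$U$ containing $I_v$. Then every boundary torus of $Y_{U'}$ has zero
cohomology with coefficients in $\chi\otimes\Sym^k$, for all $k\geq0$, both
over $\C$ and over $\Fb$ with $p\nmid N$.
\end{lem}
\proof
Write $q=q_v$, so that $K_v=\Q_q$. Every maximal unipotent subgroup of
$\GL_2(\Q_q)$ consists of the matrices
$$
u(s)=1+s\begin{pmatrix}-xy&x^2\\-y^2&xy\end{pmatrix}\qquad(s\in\Q_q),
$$
for some $x,y$ in $\Z_q$ which are not both divisible by $q$. If $q\mid y$,
then $u(1)$ lies in $I_v$ and maps to $(x^2,0)$ in $(\Z/q\Z)^2$. If
$q\nmid y$, then $u(q)$ lies in $I_v$ and maps to $(0,-y^2)$. In either
case, $\chi_v$ is non-trivial on this element. By approximation in the
additive group of $K$, the fundamental group of each boundary torus
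therefore contains an element on which $\chi$ is a primitive $q$-th root of
unity. This element acts on the coefficients without the eigenvalue $1$, and
the lemma follows because the fundamental group is abelian.
\qed

\medskip

Let $X$ be the compact manifold with boundary whose interior is
$\Gamma\backslash\mathbb{H}^3$. Its Euler characteristic is zero. For a
loxodromic element $\gamma$ of $\Gamma$, let $\lambda_\gamma$ be the
eigenvalue with $|\lambda_\gamma|>1$. The number of conjugacy classes with
$|\lambda_\gamma|^2\leq y$ is $O(y^2)$ (see \cite{Sa}). Hence the product
$$
R_X(j)\,=\,\prod_\gamma\,(1-\lambda_\gamma^{-2j}),
$$
taken over the primitive loxodromic classes, converges absolutely for
$j\geq3$. Choose an essential closed curve on each boundary torus, and let
$\omega$ be the sum of these curves. We shall rely on the following result
of \cite{MP}. It holds for every orientable hyperbolic $3$-manifold of
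finite volume, and is due to M\"uller \cite{Mu} for closed manifolds.

\begin{thm}\label{mp}
Let $m\geq 2$, and take coefficients in $\Sym^{2m}(\C^2)$. Then
$H_0(X)=H_3(X)=0$. As $w$ runs over a basis of $H^0(\partial X)$, the
classes $w\otimes\omega$ and $w\otimes[\partial X]$ form bases of $H_1(X)$
and $H_2(X)$. If $T_m(X)$ denotes the absolute value of the Reidemeister
torsion with respect to these bases, then
\begin{equation}\label{mpf}
\log\frac{T_m(X)}{T_2(X)}\,=\,\sum_{j=3}^m\log|R_X(j)|
-\frac{\operatorname{vol}(X)}{\pi}\bigl(m(m+1)-6\bigr).
\end{equation}
\end{thm}

Fix a triangulation of $X$, and a lift of each cell to the universal cover.
With the monomial basis of $\Sym^{2m}$, this makes
$C_*(X,\chi\otimes\Sym^{2m})$ a based complex of free modules over the ring
of integers of $F$. Define $\cZ$ to be the set of all numbers
$\lambda_\gamma^{-2}$ and their complex conjugates. Let $n(\gamma)$ be the
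integer such that $\gamma$ is the $n(\gamma)$-th power of a primitive
element, and let $w(\gamma)\in\Z$ be the sum of the $\chi(\gamma)$ over all
generic $\chi$. For $z$ in $\cZ$, put
$$
a(z)\,=\,\frac12\sum_{\lambda_\gamma^{-2}=z}\frac{w(\gamma)}{n(\gamma)}
+\frac12\sum_{\lambda_\gamma^{-2}=\bar z}\frac{w(\gamma)}{n(\gamma)},
$$
where both sums are over loxodromic conjugacy classes. The count of classes
recalled above gives
\begin{equation}\label{conv}
\sum_{z\in\cZ}|a(z)|\,|z|^3<\infty,\qquad \sup_{z\in\cZ}|z|<1 .
\end{equation}

\begin{prop}\label{tau}
For $m\geq 3$ and $\chi$ generic, the complex $C_*(X,\chi\otimes\Sym^{2m})$
is acyclic over $F$. Let $\tau_m\in F^\times$ be the product of the torsions
of these complexes, over all generic $\chi$. Then there is a polynomial $P$
of degree at most $2$ such that
\begin{equation}\label{exp}
\log|\tau_m|\,=\,P(m)+\sum_{z\in\cZ}a(z)\,\frac{z^{m+1}}{1-z}
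\qquad(m\geq3).
\end{equation}
\end{prop}
\proof
Let $D$ be a subset of the set of cyclic factors of $\Delta$, let $\Delta_D$
be the product of the factors in $D$, and let $X_D$ be the corresponding
covering of $X$. Apply Theorem \ref{mp} to $X_D$ and the full inverse image
of $\omega$. The chain complex of $X_D$ is the direct sum of the complexes
$C_*(X,\chi\otimes\Sym^{2m})$, where $\chi$ runs over the characters of
$\Delta_D$. The maps $w\mapsto w\otimes\omega$ and
$w\mapsto w\otimes[\partial X]$ respect this decomposition. Hence they
identify $H^0(\partial X,\chi\otimes\Sym^{2m})$ with each of the two
homology groups of the $\chi$-component. In particular, this component is
acyclic when $\chi$ is generic, by Lemma \ref{cusp}.

For every $\chi$, let $T_m(\chi)$ be the absolute value of the torsion of the
$\chi$-component, relative to the bases given by these identifications. It
does not depend on $D$. The change of basis which effects the decomposition
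is the same for every cell, and its determinant cancels because the Euler
characteristic is zero. Thus $T_m(X_D)=\prod_\chi T_m(\chi)$. Similarly,
$$
R_{X_D}(j)=\prod_\chi\prod_\gamma
\bigl(1-\chi(\gamma)\lambda_\gamma^{-2j}\bigr),
$$
with $\chi$ running over the characters of $\Delta_D$, and $\gamma$ over the
primitive classes of $\Gamma$. Now multiply \eqref{mpf} for $X_D$ by
$(-1)^{\#D}$, and sum over $D$. Only the generic characters survive, each
with coefficient $1$. On expanding the logarithms, we obtain
$$
\log|\tau_m|=P_0(m)-\sum_{j=3}^m\,\sum_{z\in\cZ}a(z)z^j,
$$
where $P_0$ has degree at most $2$. Summing the geometric series gives
\eqref{exp}.
\qed

\begin{lem}\label{height}
The logarithmic Weil height of $\tau_m$ is $O(m^2)$. If $p>2m$, $p\nmid N$,
and $\tau_m$ is not a unit at some prime $\fp$ above $p$, then $(2m,p)$ is a
torsion pair.
\end{lem}
\proof
The boundary matrices have $O(m)$ rows and columns. Their entries are
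algebraic integers, all of whose conjugates have absolute value $e^{O(m)}$.
Thus every minor has height $O(m^2)$. The first assertion follows, since the
torsion is an alternating product of three minors.

If the complex is acyclic modulo $\fp$, its torsion is a unit at $\fp$. So,
under the second hypothesis, the homology modulo $\fp$ is non-zero for some
generic $\chi$. As $\Sym^{2m}$ is self-dual for $p>2m$, we get
$H^*(\Gamma,V_{2m})\neq0$ for the generic character $\chi^{-1}$. Here
$H^0=0$ by Lemma \ref{cusp}, and $H^3=0$ because $X$ has a boundary. The
Euler characteristic being zero, we must have $H^1\neq0$.
\qed

\medskip

The coefficients $a(z)$ are sums of terms of both signs, and we next exhibit
some which do not vanish. Let
$$
\gamma_0=\begin{pmatrix}1&1\\N&N+1\end{pmatrix}\in\Gamma,\qquad
\lambda_0=\lambda_{\gamma_0},\qquad
\cR=\{\lambda_0^{-2j}\ :\ j\geq1,\ j\equiv1\bmod N\}.
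$$
The members of $\cR$ are units of the real quadratic field
$\Q(\sqrt{N(N+4)})$, in which $q_\fq$ is ramified.

\begin{lem}\label{node}
Let $r\in\cR$. Then $a(r)\gg 1/\log(1/r)$. Moreover, if $z\in\cZ$ and $z/r$
is a root of unity, then $z=r$.
\end{lem}
\proof
Write $r=\lambda^{-2}$ with $\lambda=\lambda_0^j$, and put
$t=\lambda+\lambda^{-1}$. We have $t-2=N\,h_j(N+2)$, where $h_j$ is an
integer polynomial with $h_j(2)=j^2$. Hence each $q_v$ divides $t-2$ exactly
once. Any $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$
which contributes to $a(r)$ has trace $\pm t$, and the sign is positive
because the trace is $2$ modulo $\fq$. Therefore
$$
bc=(a-1)(d-1)+t-2
$$
has valuation $1$ at each $v$ in $\Sigma$. Thus every coordinate of the
image of $\gamma$ in $\Delta$ is non-zero, and
$w(\gamma)=(-1)^{2\#\Sigma}=1$. It follows that
$a(r)\geq 1/n(\gamma_0^j)\gg1/j$.

For the second assertion, write $z=(\zeta\lambda)^{-2}$, where $\zeta$ is a
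root of unity and $\zeta\lambda+(\zeta\lambda)^{-1}$ lies in $\cO$. Then
$\zeta$ has degree at most $8$ over $\Q$, and so $q_\fq$ is unramified in
$K(\zeta)$. Hence there is an automorphism of $K(\zeta,\lambda)$ over
$K(\zeta)$ sending $\lambda$ to $\lambda^{-1}$. As it fixes
$\zeta\lambda+(\zeta\lambda)^{-1}$, we get
$(\zeta-\zeta^{-1})(\lambda-\lambda^{-1})=0$. Thus $\zeta=\pm1$.
\qed

\begin{lem}\label{form}
Let $r\in\cR$ be sufficiently small, let $d\geq1$, and put
$J=\lfloor r^{-3}\rfloor$, $B=\exp(dr^{-3})$. There exist integers
$b_0,\dots,b_J$, with $\sum|b_j|\leq B$, such that
$$
\Theta(n,d)=\sum_{j=0}^Jb_j\log|\tau_{n+jd}|
$$
satisfies $B^{-1}r^n\leq|\Theta(n,d)|\leq Br^n$ for all $n\geq2dr^{-3}$. The
bound imposed on $r$ is independent of $d$.
\end{lem}
\proof
For $z$ in $\cZ$, we have $z^d+z^{-d}\in\cO$. Hence the monic quartic
polynomial $f_z$ with roots $z^{\pm d},\bar z^{\pm d}$ has coefficients in
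$\Z$. Define
$$
Q(T)=\sum_jb_jT^j=(T-1)^3\prod_{z\neq r,\ |z|\geq r^2}f_z(T).
$$
Each $z$ in the product is determined by an element of $\cO$ of absolute
value at most $2/r$, so that $\deg Q=O(r^{-2})$. Write $\|Q\|=\sum|b_j|$.
Since $\|f_z\|\leq16r^{-4d}$, we have $\log\|Q\|=O(dr^{-2}\log(1/r))$. By
Lemma \ref{node}, $Q(r^d)$ is a non-zero quadratic integer. Its conjugate is
$Q(r^{-d})$, whence
$$
\|Q\|^{-1}r^{d\deg Q}\leq|Q(r^d)|\leq\|Q\| .
$$
The factor $(T-1)^3$ removes the polynomial $P$ from \eqref{exp}, and we are
left with
$$
\Theta(n,d)=\kappa r^n+\sum_{|z|<r^2}a(z)Q(z^d)\frac{z^{n+1}}{1-z},\qquad
\kappa=\frac{a(r)Q(r^d)\,r}{1-r}.
$$
By \eqref{conv} and Lemma \ref{node}, we have
$\log|\kappa|=O(dr^{-2}\log(1/r))$, and the sum on the right is
$O(\|Q\|r^{2n-4})$. So, for small $r$, we have $\deg Q\leq J$, $\|Q\|\leq B$
and $2/B\leq|\kappa|\leq B/2$, and the sum has absolute value at most
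$Br^{2n}$. This is at most $B^{-1}r^n$ when $n\geq2dr^{-3}$.
\qed

\begin{lem}\label{count}
Let $r$ and $J$ be as in Lemma \ref{form}, put $L=\log(1/r)$, and let $x$ be
a sufficiently large integer. Suppose given $h$ progressions
$$
\{n_i+jd_i\ :\ 0\leq j\leq J\}\subset(x,2x]\qquad(1\leq i\leq h),
$$
with $d_ir^{-3}\leq\log x$ and $n_{i+1}-n_i\geq 4(\log x)/L$. Let $S$ be a
finite set of rational primes such that $\tau_m$ is a unit outside $S$ for
every $m$ in these progressions. Then
$$
h\leq 6\,[F:\Q]\,(\#S+1).
$$
\end{lem}
\proof
Put $\Theta_i=\Theta(n_i,d_i)$. Lemma \ref{form} applies with $B\leq x$, and
gives $0<|\Theta_{i+1}|\leq x^{-2}|\Theta_i|$. Hence the sums
$\sum e_i\Theta_i$, with integers $0\leq e_i\leq x$, are all distinct. Each
of them is of the form $\log|\xi|$, where $\xi\in F^\times$ is a unit outside
$S$. By Lemma \ref{height} and the inequality $h\leq x$, the height of $\xi$
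is $O(x^5)$.

We count these $\xi$ in another way. The order of $\xi$ at each prime of $F$
above $S$ is $O(x^5)$. Once these orders are given, $\xi$ is determined up
to a unit of $F$ of height $O(x^5)$, and there are $O(x^{5[F:\Q]})$ such
units. Thus $x^h\leq x^{6[F:\Q](\#S+1)}$ for large $x$.
\qed

\medskip

We turn to the proof of Theorem \ref{pairs}. Let $\mathcal{M}$ be the set of
$m\geq3$ such that $\tau_m$ is a unit at all primes above the $p>2Am$. By
Lemma \ref{height}, assertion (i) will follow if $\mathcal{M}$ has density
zero. If it does not, there exist $\delta>0$ and arbitrarily large integers
$x$ such that $\mathcal{M}$ has at least $\delta x$ elements in $(x,2x]$.
Fix $r$ in $\cR$ so small that Lemma \ref{form} applies and
\begin{equation}\label{big}
\delta L>400A\,[F:\Q].
\end{equation}
By Szemer\'edi's theorem \cite{Sz}, there is an integer $W$ such that any
$\delta W/2$ members of a block of $W$ consecutive integers include a
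progression of $J+1$ terms. Divide $(x,2x]$ into blocks of length $W$. For
large $x$, at least $\delta x/(3W)$ of them contain $\delta W/2$ or more
elements of $\mathcal{M}$. Among these blocks, keep every $s$-th one, where
$s=1+\lceil4(\log x)/(LW)\rceil$, and choose a progression in $\mathcal{M}$
from each block which is kept. For large $x$, the hypotheses of Lemma
\ref{count} hold with
$$
h\geq\frac{\delta Lx}{13\log x},\qquad S=\{p\ :\ p\leq4Ax\}.
$$
Since $\#S+1\leq5Ax/\log x$, this contradicts \eqref{big}, and (i) is
proven.

For (ii), note that consecutive members of $\cR$ have a fixed ratio. Thus,
for large $x$, we can choose $r$ in $\cR$ with
$(\log x)^{1/4}\leq1/r\leq(\log x)^{1/3}$. Apply Lemma \ref{count} with
$$
d_i=1,\qquad n_i=x+i\,\lceil4(\log x)/L\rceil,\qquad
h=\lfloor Lx/(10\log x)\rfloor .
$$
It shows that there are $\gg x\log\log x/\log x$ primes above which some
$\tau_m$ with $x<m\leq2x$ is not a unit. If $c>0$ is small enough, at least
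half of them exceed $c\,x\log\log x$, by Chebyshev's estimate. By Lemma
\ref{height}, each of these belongs to a torsion pair with $k=2m\leq4x$.
Replacing $x$ by $\lfloor x/4\rfloor$, we obtain (ii).
\qed

\section{Ramification of the Galois representations}

Throughout this section, $\psi$ denotes an arbitrary eigensystem of weight
$k$ modulo $p$, where $p\geq5$ and $p\nmid N$. Theorems \ref{t1} and
\ref{t2}, and their variants for general $K$, follow on combining Theorem
\ref{pairs} with the next result.

\begin{thm}\label{image}
The representation $\rho_\psi$ is irreducible, and its projective image has
order divisible by $q_\fq$. If $\Sigma$ contains a prime above $2$, then
$\rho_\psi(G_K)$ contains a conjugate of $\SL_2(\F_p)$.
\end{thm}

Let $\mathcal{G}$ be the absolute Galois group of a local field, and let
$\mathcal{G}^u$ be its ramification groups in the upper numbering. The {\it
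depth} of a representation of $\mathcal{G}$, or of the Weil group, is the
least $u_0\geq0$ such that it is trivial on $\mathcal{G}^u$ for all $u>u_0$.
By the Hasse-Arf theorem, a representation with finite abelian image has
integral depth.

\begin{prop}\label{half}
For each $v$ in $\Sigma$, the restriction of $\rho_\psi$ to the
decomposition group of at least one of $v$ and $\bar v$ has depth $1/2$.
\end{prop}

Before proving this, we recall what is needed about unitary groups. Fix $v$
in $\Sigma$, and write $q=q_v$. Let $G$ be the quasi-split unitary group
$U(2,2)$ over $\Q$ attached to $K$, and let $\mathcal{P}$ be its Siegel
parabolic subgroup, with Levi factor $M=\operatorname{Res}_{K/\Q}\GL_2$. Let
$\cU$ be the principal congruence subgroup of $G(\hat\Z)$ of level $pN^2$.
Write $\cX$ for the locally symmetric space of $G$ of level $\cU$, and
$\partial\cX$ for its Borel-Serre boundary. Put $Y=Y_{\cU\cap M}$. Let
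$\mathbb{T}$ be the spherical Hecke algebra of $G$ over $\Z_p$, at the primes
not dividing $pN\,\mathrm{disc}(K)$. It acts on the cohomology of $Y$
through the unnormalized Satake map. The place $v$ identifies $G(\Q_q)$ with
$\GL_4(\Q_q)$. We use the following three facts.

\smallskip

(a) (\cite[\S5.2]{Sc}, \cite[\S3]{NT}.) The stratum of $\partial\cX$
attached to $\mathcal{P}$ is open, and is a disjoint union of pieces indexed
by $\mathcal{P}(\A_f)\backslash G(\A_f)/\cU$. The piece $\cX_1$ belonging to
the identity is a torus bundle over $Y$ which has a section. The maps
\begin{equation}\label{maps}
H^j_c(Y,\Fb)\longrightarrow H^j_c(\cX_1,\Fb)\longrightarrow
H^j(\partial\cX,\Fb)
\end{equation}
commute with $\mathbb{T}$.

\smallskip

(b) (\cite[Theorem 4.3.1]{Sc}.) Let $R$ be a commutative $\Z_p$-subalgebra
of the Hecke algebra of $G(\A_f^p)$ relative to $\cU^p$. Every homomorphism
$R\to\Fb$ which occurs in $H_c^*(\cX,\Fb)$ is the reduction of a system of
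eigenvalues of $R$ on holomorphic cusp forms. These forms have level $\cU^p$
away from $p$, and their scalar weight may be taken as large as we please.
We stress that $R$ is allowed to contain operators at ramified primes.
Scholze's theorem is stated for completed cohomology, and the form given
here follows by the Hochschild-Serre spectral sequence.

\smallskip

(c) (\cite[Theorem 2.3.3]{ACC}.) A cohomological cuspidal automorphic
representation $\Pi$ of $G$ has an associated representation
$r_\Pi:G_K\to\GL_4(\overline\Q_p)$. Its Frobenius-semisimple Weil-Deligne
representation at the split place $v$ is, up to an unramified twist, the
Langlands parameter of $\Pi_q$. If the eigenvalues of $\mathbb{T}$ on $\Pi$
reduce to those deduced from $\psi$ by the Satake map, then the semisimplified
reduction of $r_\Pi$ is
\begin{equation}\label{sum}
\rho_\psi\oplus(\rho_\psi^{c})^{\vee}\varepsilon^{-3}
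\end{equation}
(see \cite[\S5]{NT}). Here $c$ is complex conjugation, and $\varepsilon$ is
the cyclotomic character modulo $p$.

\medskip

The group $M(\Q_q)=\GL_2(K_v)\times\GL_2(K_{\bar v})$ is block diagonal in
$\GL_4(\Q_q)$. We number the basis so that $\GL_2(K_v)$ is the first block.
Let $\mathcal{J}$ be the pro-$q$ group of all $g$ in $\GL_4(\Z_q)$ which are
congruent to the identity modulo $q$, except possibly in the entries
$g_{12},g_{13},g_{14}$. Fix a non-trivial character $\mathbf{e}$ of
$\Z/q\Z$. For $\alpha,\beta$ in $(\Z/q\Z)^\times$, the formula
\begin{equation}\label{theta}
\theta(g)=\mathbf{e}\,(\alpha g_{12}+\beta g_{21}/q)
\end{equation}
defines a character of $\mathcal{J}/\cU_q$. We have
$\mathcal{J}\cap M=I_v\times(1+qM_2(\Z_q))$. The restriction of $\theta$ to
$\mathcal{J}\cap\mathcal{P}$ factors through the projection onto this group.

\begin{lem}\label{lift}
There is a cohomological cuspidal representation $\Pi$ of $G$ such that
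$\Pi_q$ contains a character of $\mathcal{J}$ of the form \eqref{theta}, and
such that the semisimplified reduction of $r_\Pi$ is \eqref{sum}, or a
cyclotomic twist of its dual.
\end{lem}
\proof
Let $U'$ be the group which is equal to $\mathcal{J}\cap M$ at $q$, and to
$\cU\cap M$ away from $q$. It is normal in $U$, and it acts on $V_k$ through
the scalar $\chi_v$. By the Hochschild-Serre spectral sequence, $\psi$
occurs in $H^j(Y_{U'},\chi_v)$ for some $j$. By Lemma \ref{cusp}, this group
is the same as $H_c^j(Y_{U'},\chi_v)$. The covering $Y\to Y_{U'}$ has degree
a power of $q$, and so pull-back to $Y$ is injective. We obtain a class
$y\in H_c^j(Y,\Fb)$ with Hecke eigenvalues $\psi$, whose image in
$H^j(Y,\Fb)$ is non-zero. Since $\chi$ is generic, $\mathcal{J}\cap M$ acts
on $y$ through a character $\theta$ of the form \eqref{theta}.

Let $y'$ be the image of $y$ under \eqref{maps}, and put
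$$
y''=[\mathcal{J}:\cU_q]^{-1}\sum_{g\in\mathcal{J}/\cU_q}\theta(g)^{-1}g\,y'.
$$
We compute the restriction of $y''$ to $\cX_1$. An element $g$ outside
$(\mathcal{J}\cap\mathcal{P})\cU_q$ moves $\cX_1$ to a different piece of
the stratum, and so contributes zero. Every other $g$ contributes the
pull-back of $y$ to $H^j(\cX_1,\Fb)$. This pull-back is non-zero, because
the torus bundle has a section. Hence the restriction of $y''$ is a non-zero
class multiplied by a power of $q$, and $y''\neq0$. Thus $y''$ is an
eigenvector for $\mathbb{T}$, on which $\mathcal{J}$ acts by $\theta$.

By the exact sequence of the boundary, the same eigenvalues of $\mathbb{T}$
and $\mathcal{J}$ occur in $H^j(\cX,\Fb)$ or in $H_c^{j+1}(\cX,\Fb)$. In the
first case, Poincar\'e duality shows that the contragredient eigenvalues
occur in $H_c^*(\cX,\Fb)$. This replaces $\theta$ by $\theta^{-1}$, and
\eqref{sum} by a cyclotomic twist of its dual. Now let $e$ be the sum of the
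idempotents attached to the characters $\theta^a$ of $\mathcal{J}/\cU_q$,
for $a$ in $(\Z/q\Z)^\times$. It has coefficients in $\Z[1/q]$, and commutes
with $\mathbb{T}$. Apply (b) to $R=\mathbb{T}[e]$. We obtain a holomorphic
cuspidal eigenform of large weight, on which the eigenvalue of $e$ is
congruent to $1$, and is therefore $1$. Any irreducible constituent $\Pi$ of
the representation generated by this form has the required properties.
\qed

\medskip

We now deduce Proposition \ref{half}. We have $\mathcal{J}=1+\mathfrak{P}$,
where $\mathfrak{P}$ is the radical of the hereditary order of period $2$ in
$M_4(\Q_q)$ with blocks of sizes $1$ and $3$. Lift $\alpha$ and $\beta$ to
$\Z_q^\times$. In terms of the matrix units $E_{ij}$, the character
\eqref{theta} is
$$
g\mapsto\mathbf{e}\bigl(\operatorname{tr}b(g-1)\bigr),\qquad
b=\alpha E_{21}+\beta q^{-1}E_{12}\in\mathfrak{P}^{-1}.
$$
The characteristic polynomial of $qb^2$ is $T^2(T-\alpha\beta)^2$, which is
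not congruent to $T^4$ modulo $q$. Hence $(\mathcal{J},\theta)$ is an
unrefined minimal type of depth $1/2$, and $\Pi_q$ has depth $1/2$ by the
theorem of Moy and Prasad \cite{MoP}. The local Langlands correspondence for
$\GL_4$ preserves depth (see \cite{ABPS}). By (c), $r_\Pi$ has depth $1/2$ at
$v$.

The image of the wild inertia group of $v$ under $r_\Pi$ is a finite
$q$-group, and $q\neq p$. So its kernel is unchanged by reduction modulo $p$
and semisimplification. Duality and cyclotomic twists do not alter the
depth. It follows that \eqref{sum} has depth $1/2$ at $v$. In other words,
the larger of the depths of $\rho_\psi$ at $v$ and $\bar v$ is $1/2$.
\qed

\medskip

Finally, we prove Theorem \ref{image}. Apply Proposition \ref{half} with
$v=\fq$, and let $\sigma$ be the resulting local representation of depth
$1/2$. The image of $\sigma$ is not abelian, by the Hasse-Arf theorem. As
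$\rho_\psi$ is semisimple, it must be irreducible. Suppose that wild inertia
acted in $\sigma$ by scalars. Since $q_\fq$ is odd, $\sigma$ and
$\det\sigma$ would have the same kernel on wild inertia, and the character
$\det\sigma$ would have depth $1/2$. This is impossible. Hence $q_\fq$
divides the order of the projective image, which is therefore none of $A_4$,
$S_4$, $A_5$.

Now assume that $\Sigma$ contains a prime above $2$. By Proposition
\ref{half}, there is a place $w$ above $2$ at which $\rho_\psi$ has depth
$1/2$. Suppose that $\rho_\psi$ is induced from a quadratic extension $K'$
of $K$, and let $\eta$ be the quadratic character of $K'/K$. As $\eta$
occurs in $\rho_\psi\otimes\rho_\psi^\vee$, its depth at $w$ is at most
$1/2$. This depth is an integer, and so $\eta$ is tamely ramified at $w$.
A quadratic character which is tamely ramified in residue characteristic $2$
is unramified. Thus $K'/K$ is unramified at $w$, and the restriction of
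$\rho_\psi$ to $G_{K'}$ still has depth $1/2$ above $w$. But this
restriction is a sum of two characters, contrary to the Hasse-Arf theorem.

Hence the projective image is not dihedral either. By Dickson's
classification of the finite subgroups of $\operatorname{PGL}_2(\Fb)$, it is
conjugate to $\operatorname{PSL}_2(\F_{p^f})$ or
$\operatorname{PGL}_2(\F_{p^f})$ for some $f\geq1$. Since $p\geq5$, the
commutator subgroup of $\rho_\psi(G_K)$ is then conjugate to
$\SL_2(\F_{p^f})$. Theorem \ref{image} follows, and with it Theorems
\ref{t1} and \ref{t2}.
\qed

\end{document}
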